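# Homeomorphic toric manifolds need not be diffeomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth projective toric varieties that are homeomorphic but not diffeomorphic, answering a question of Masuda and Suh. We also show that the cohomology ring of a toric manifold does not determine its 2-local stable homotopy type, and that generalized Bott manifolds are not cohomologically rigid. For quasitoric manifolds, cohomological rigidity first fails at second Betti number three.

## 1. Introduction

A *toric manifold* is a smooth compact complex toric variety. A *generalized Bott manifold* is obtained from a point by repeatedly projectivizing sums of complex line bundles. It is a projective toric manifold, and hence also a quasitoric manifold in the sense of Davis and Januszkiewicz [DJ].

Masuda and Suh asked whether the integral cohomology ring determines a toric manifold up to homeomorphism [MS, Problem 1]. They also asked [MS, Problem 4]:

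> Are two toric manifolds diffeomorphic if they are homeomorphic?

**Previous results.** The cohomology ring determines the diffeomorphism type of Bott manifolds [CHJ] and of two-stage generalized Bott manifolds [CMS]. It determines the homeomorphism type of quasitoric manifolds with $b_2\le2$ [CPS]. Wiemeler [W] proved that *equivariantly* homeomorphic quasitoric manifolds are diffeomorphic. Hasui and Kishimoto proved that the ring determines the $p$-local stable homotopy type of a quasitoric manifold of dimension at most $2p^2-4$. They asked whether this holds in all dimensions [HK, Problem 1.1].

Fu, Gong, Ivanov and Li [FGIL] recently disproved cohomological rigidity. Their smallest toric examples have $b_2=5$, and their smallest quasitoric examples have $b_2=4$. Their pairs are not homotopy equivalent but are stably homotopy equivalent, so they answer neither [MS, Problem 4] nor [HK, Problem 1.1]. Rigidity of generalized Bott manifolds also remained open; see [SF].

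**New results.**

**Theorem A.** *There are generalized Bott manifolds, with $b_2=11$, that are homeomorphic but not diffeomorphic.*

**Theorem B.** *There are generalized Bott manifolds with isomorphic integral cohomology rings that are not stably homotopy equivalent, even after localization at $2$.*

**Theorem C.** *Pairs with isomorphic integral cohomology rings and different homotopy types exist among*

1. *generalized Bott manifolds with $b_2=4$;*
2. *quasitoric manifolds with $b_2=3$.*

By [CPS], the value $3$ is optimal. The dimension in Theorem A is not made explicit by our proof. We do not decide whether homotopy equivalent toric manifolds are homeomorphic.

**Method.** Bahri and Bendersky [BB] computed the $KO$-theory of quasitoric manifolds by splitting mod 2 cohomology into pairs joined by $Sq^2$ and unpaired classes. Only the unpaired classes contribute torsion or odd-degree groups, and the top class of a spin manifold is unpaired.

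We use both sides of this idea. For Theorem A we arrange that certain relative classes are all paired. This controls every choice of tangential structure, so that a bordism class becomes a diffeomorphism invariant. For Theorems B and C, the unpaired top class of a spin submanifold distinguishes two tangent bundles.

Our ring isomorphisms rest on the identity $(u+v)^2=(u-v)^2$ for $uv=0$, which also underlies [FGIL]. Lin's theorem, which detects our bordism class, has been applied before to symmetries of exotic spheres; see [BQ].

## 2. Tools

Write $L(a)$ for the line bundle with first Chern class $a$, and $\cong_s$ for stable isomorphism of real bundles. If $F\to Y$ is a complex bundle and $\xi$ is the hyperplane bundle of $P(F)$, then
$$TP(F)\cong_s TY\oplus (F\otimes\xi).$$
For a line bundle $L$ we have $P(\mathbb C\oplus L)=S(L\oplus\mathbb R)$, with stable tangent bundle $TY\oplus L$. Pullbacks are suppressed from the notation.

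Let $r$ denote realification. For a finite complex $Y$, let $J(Y)$ be the image of $\widetilde{KO}(Y)$ in the finite group $[Y,BG]$ of stable spherical fibrations. We use the following classical facts.

- **Bott.** Complexification $\widetilde{KO}(S^{8j})\to\widetilde K(S^{8j})$ is an isomorphism. Realification $\widetilde K(S^{8j+2})\to\widetilde{KO}(S^{8j+2})=\mathbb Z/2$ is onto. If $\omega$ generates $\pi_{15}SO$, then $\omega\eta$ generates $\pi_{16}SO=\mathbb Z/2$.
- **Adams** [Ad, IV]. The map $J:\pi_iSO\to\pi_i^s$ is injective for positive $i\equiv0,1\pmod 8$.
- **Milnor** [Mi]. Every real vector bundle over $S^{16}$ has $w_{16}=0$.
- **Atiyah** [At]. For a closed manifold $Y$, the Thom spectrum $Y^{-TY}$ is dual to $Y_+$. Homotopy equivalences preserve $J(TY)$.

The first lemma is the form of the Bahri–Bendersky argument that we need.

**Lemma 2.1.** *Let $Y$ be a closed manifold with free integral cohomology concentrated in even degrees. Let $F\to Y$ have positive even complex rank, and let $\xi$ be the hyperplane bundle of $P(F)$. Then the pullbacks*
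$$KO^{-1}(Y)\to KO^{-1}(P(F\oplus\mathbb C)),\qquad KO^{-1}(P(F))\to KO^{-1}(S(\xi\oplus\mathbb R))$$
*are isomorphisms.*

*Proof.* Both projections have a section whose collapse gives the Thom space $\Theta$ of $\xi$ over $P(F)$. It suffices to show $\widetilde{KO}^{-1}(\Theta)=0$.

Put $z=c_1(\xi)$ and let $U$ be the Thom class. Then $\widetilde H^*(\Theta;\mathbb F_2)$ is free over $H^*(Y;\mathbb F_2)$ on the classes $Uz^i$ with $0\le i<\operatorname{rank}F$. Here $Sq^2$ is a derivation, and
$$Sq^2(Uz^i)=(i+1)Uz^{i+1}.$$
The generators are therefore paired, and the $Sq^2$-homology vanishes.

In the Atiyah–Hirzebruch spectral sequence, the terms of odd total degree are $\widetilde H^{2i}(\Theta;KO^{-8j-1})$. The incoming $d_2$ is $Sq^2$ composed with reduction mod 2, and that reduction is onto. The outgoing $d_2$ is $Sq^2$. So all these terms vanish at $E_3$. ∎

For a vector bundle $\tau$ over $Z$, let $\Omega_*(Z;\tau)$ be the bordism group of closed manifolds $Q$ with a map $f:Q\to Z$ and an isomorphism $TQ\cong_s f^*\tau$. Up to a shift, these are the homotopy groups of $Z^{-\tau}$.

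Let $t$ be the hyperplane bundle on $\mathbb{CP}^\infty$ and $\lambda$ the real line bundle on $\mathbb{RP}^\infty$. The standard tangent isomorphisms define classes
$$[\mathbb{CP}^N]\in\Omega_{2N}(\mathbb{CP}^\infty;(N+1)t),\qquad [\mathbb{RP}^k]\in\Omega_k(\mathbb{RP}^\infty;(k+1)\lambda).$$

**Lemma 2.2.** *Let $Z$ be a finite complex and let $a\in\Omega_*(Z;\tau)$ have order two. Then, for all sufficiently large $N$,*
$$a\times[\mathbb{CP}^N]\ne0\quad\text{in }\Omega_*(Z\times\mathbb{CP}^\infty;\tau\oplus(N+1)t).$$

*Proof.* Let $P_{-k-1}^\infty$ be the Thom spectrum of $-(k+1)\lambda$. The classes $[\mathbb{RP}^k]$ are the standard compatible maps $S^{-1}\to P_{-k-1}^\infty$. Lin's theorem [L] says that
$$S^{-1}\to\operatorname{holim}_kP_{-k-1}^\infty$$
is 2-completion.

Smashing with the finite spectrum $Z^{-\tau}$ commutes with this limit. There is no $\lim^1$ term, because the homotopy groups of $Z^{-\tau}\wedge P^\infty_{-k-1}$ are finite for even $k$. The class $a$ survives 2-completion. Hence $a\times[\mathbb{RP}^k]\ne0$ for all large $k$.

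On the circle bundle $S(t^2)$, the double cover $S(t)$ defines a real line bundle $\lambda$ with $t\cong\lambda\otimes\mathbb C$. Passing to this circle bundle gives a homomorphism
$$\Omega_*(Z\times\mathbb{CP}^\infty;\tau\oplus(N+1)t)\to\Omega_{*+1}(Z\times\mathbb{RP}^\infty;\tau\oplus(2N+2)\lambda).$$
It sends $a\times[\mathbb{CP}^N]$ to $a\times[\mathbb{RP}^{2N+1}]$, since both standard structures descend from $TS^{2N+1}\oplus\mathbb R=\mathbb C^{N+1}$. ∎

## 3. A cohomology automorphism

Let $B=(\mathbb{CP}^1)^\ell$ with $\ell\in\{4,8\}$, and let $h_1,\dots,h_\ell$ be the standard generators of $H^2(B)$. The manifold $B$ is stably parallelizable. Put $H_i=L(h_i)$ and
$$\beta=\prod_i(H_i-1)\in\widetilde K(B).$$
This is the pullback of a generator under the collapse $q:B\to S^{2\ell}$.

Since $H_i+H_i^{-1}=2$ in $K(B)$, the sum of $\prod_{i\in S}H_i^{\pm1}$ over all choices of signs is $2^{|S|}$. We can use this to remove the negative line bundle terms of $\beta$. So there is a sum of line bundles $E_0$ with $[E_0]-\operatorname{rank}E_0=\beta$. Fix $E_0$ and set
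$$E=E_0\oplus\mathbb C^N,\qquad N\ge1,\qquad n=\operatorname{rank}E\ \text{ even},\quad n>2\ell.$$

Let $t$ be the hyperplane bundle of $P(E)$, and put $x=c_1(t)$. For $k\in\{1,2\}$, define the generalized Bott manifold
$$M_k=P(\mathbb C\oplus t^k)\longrightarrow P(E)\longrightarrow B.$$
Let $y$ be the hyperplane class of the last stage. Put $u=y+kx$ and $v=-y$, so that $u+v=kx$. Then
$$H^*(M_k)=\mathbb Z[h_1,\dots,h_\ell,x,v]\big/\big(h_i^2,\ uv,\ x^n+c_\ell(E)x^{n-\ell}\big).$$

Define
$$\sigma(h_i)=h_i,\qquad \sigma(v)=-v,\qquad \sigma(x)=x':=x-2v/k.$$
Then $\sigma(u)=u$ and $x'^2\equiv x^2\pmod{uv}$. Since $n$ and $\ell$ are even, $\sigma$ is an automorphism of $H^*(M_k)$.

*The group of graded automorphisms of $H^*(M_k)$ is finite.* Indeed, $h_1,\dots,h_\ell,u,v$ is a rational basis of $H^2$, and the quadratic relations are spanned by the $h_i^2$ and $uv$. The relations of rank one are the multiples of the $h_i^2$. The relations of rank two outside their span are the multiples of $uv$. So an automorphism permutes the lines spanned by the basis elements. It also preserves the integral lattice, which leaves finitely many possibilities.

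The next lemma turns an automorphism into a pair of manifolds.

**Lemma 3.1.** *Let $M$ be a generalized Bott manifold whose group $\Gamma$ of graded cohomology automorphisms is finite. Let $\sigma\in\Gamma$, and choose $b\in H^2(M)$ with trivial stabilizer. Put*
$$X=P(L(b)\oplus\mathbb C^{m+1}),\qquad X'=P(L(\sigma b)\oplus\mathbb C^{m+1}).$$
*Then $\sigma$ extends to an isomorphism $\hat\sigma:H^*(X)\to H^*(X')$ matching the hyperplane classes. For large $m$, every graded ring isomorphism $H^*(X)\to H^*(X')$ equals $\pm\hat\sigma$ in degree two.*

*Proof.* Such a $b$ exists because $\Gamma$ acts faithfully on the lattice $H^2(M)$. Write $z$ for either hyperplane class. The defining relations are $z^{m+1}(z+b)$ and $z^{m+1}(z+\sigma b)$, so $\hat\sigma$ exists.

Let $d=\dim_{\mathbb C}M<m$. Restriction to a fibre shows that the degree-two classes with zero $(d+1)$st power are exactly those of $H^2(M)$. So, after a change of sign, any isomorphism restricts to some $g\in\Gamma$ and sends $z$ to $z+w$ with $w\in H^2(M)$. Comparing coefficients of $z^{m+1}$ in the relations gives
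$$(m+2)w=\sigma b-gb.$$
The right side takes finitely many values, independently of $m$. For large $m$ this forces $w=0$, and then $g=\sigma$. ∎

Complex conjugation of $X$ induces $-1$ on $H^2(X)$. So for large $m$, any diffeomorphism or homotopy equivalence $X'\to X$ may be assumed to induce $\hat\sigma$.

## 4. Theorem A: the homeomorphism

In Sections 4 and 5 we take $\ell=8$ and $M=M_1$. We let $X,X'$ be as in Lemma 3.1, with $m$ odd. Both have $b_2=11$. The integers $N$ and $m$ are chosen at the end of Section 5.

### Twisted doubles

Let $W\to P(E)$ be the disc bundle of the tautological line bundle, so $\partial W=S(E)$. For an orthogonal automorphism $\psi$ of the real bundle underlying $E$, form
$$M^\psi=W_+\cup_\psi W_-$$
from two copies of $W$.

The bundle $t$ is canonically trivial on $S(E)$. Let $u$ be the first Chern class of the line bundle that is $t$ on $W_+$ and trivial on $W_-$. Define $v$ with the two halves exchanged. The classes $h_i$ come from $B$. For $\psi=\mathrm{id}$ we recover $M$ with its classes $h_i,u,v$.

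Call a map *marked* if it matches the degree-two classes of the same name. Homotopic automorphisms $\psi$ give manifolds related by a marked diffeomorphism.

By Bott's theorem and stability, $E\cong q^*R\otimes\mathbb C$, where $R$ is a real bundle of rank $n$ whose reduced class generates $\widetilde{KO}(S^{16})$. Let $c$ be the resulting conjugation of $E$. It extends to a diffeomorphism of $W$ over $B$ that takes $t$ to $t^{-1}$. Applying this to one half gives a diffeomorphism $M\to M^c$ that pulls $(h_i,u,v)$ back to $(h_i,u,-v)$.

On $R\oplus iR$ we have $c=\mathrm{id}\oplus(-\mathrm{id})$. Its class in $KO^{-1}(S^{16})$ is $\eta[R]$. Since $n$ is even, this is the nonzero reduced class, and $\det c=1$. Hence $c$ is homotopic to an automorphism $\phi$ that is the identity outside a disc $D=D^{16}\subset B$. In a unitary trivialization over $D$,
$$\phi:(D,\partial D)\to(SO(2n),1)\quad\text{represents the generator }\omega\eta\in\pi_{16}SO.$$

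Let $X^\phi=P(L(b)\oplus\mathbb C^{m+1})$ over $M^\phi$, where $b$ is the same linear combination of $h_i,u,v$ as before. We have shown that $X'$ is diffeomorphic to $X^\phi$. Under this diffeomorphism, $\hat\sigma$ becomes the isomorphism matching $h_i,u,v,z$.

### Untwisting topologically

Let $\mathcal G$ be the space of degree-one self-maps of $S^{2n-1}$, and let $\mathcal F\subset\mathcal G$ consist of the $S^1$-equivariant maps. Both are based at the identity.

**Lemma 4.1.** *Some $g\in\pi_{16}\mathcal F$ has finite order, has zero mod 2 Hurewicz image, and has the same image in $\pi_{16}\mathcal G$ as $\phi$.*

*Proof.* We use a special case of the Becker–Schultz description of these spaces [BS].

By stereographic projection, self-maps of $S^{2n-1}$ are sections of its fibrewise compactified tangent bundle, with the identity as the section at infinity. Stabilization, Atiyah duality and collapse give a map
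$$\kappa:\mathcal G\to Q(S^{2n-1}_+)\to QS^0,$$
where $Q=\Omega^\infty\Sigma^\infty$. By Freudenthal's theorem, $\kappa$ is an isomorphism on $\pi_i$ for $1\le i\le16$. It sends a generic family $f_p$ to the framed manifold $\{(p,w):f_p(w)=-w\}$.

Similarly, $\mathcal F$ is the space of sections of an $S^{2n-1}$-bundle over $\mathbb{CP}^{n-1}$. In particular it is connected. The sections that are standard outside a disc form a subspace $\mathcal F_0=\Omega^{2n-2}S^{2n-1}$. The stabilization $\mathcal F_0\to QS^1$ is $(2n-1)$-connected, so $\pi_{16}\mathcal F_0=\pi_{15}^s$.

Suppose an element of this group is represented by the framed manifold $A$. The coincidence manifold of the corresponding equivariant family is $A\times S^1$, with the invariant framing on the circle. That framed circle represents $\eta$. So $\pi_{16}\mathcal F_0\to\pi_{16}\mathcal G$ is multiplication by $\eta$.

Put $\alpha=\kappa_*\omega\in\pi_{15}QS^0$, and let $g\in\pi_{16}\mathcal F_0$ correspond to $\alpha$. It has finite order, and $\kappa_*g=\alpha\eta=\kappa_*\phi$.

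The ring $H^*(SO;\mathbb F_2)$ is generated by the cohomology suspensions of the Stiefel–Whitney classes. By Milnor's theorem, $\omega$ therefore has zero mod 2 Hurewicz image. The same follows for $\alpha$, then for the composite $S^{16}\to\Sigma QS^0\to QS^1$, and hence for $g$. ∎

**Proposition 4.2.** *There is a marked homeomorphism $M\to M^\phi$. Consequently $X$ and $X'$ are homeomorphic.*

*Proof.* The fibre $W_0$ of $W\to B$ is the mapping cylinder of $S^{2n-1}\to\mathbb{CP}^{n-1}$, that is, $\mathbb{CP}^n$ minus an open ball. Each element of $\mathcal F$ induces a self-map of $W_0$ and, by coning, of $\mathbb{CP}^n$. This defines a map $\mathcal F\to\operatorname{hAut}(\mathbb{CP}^n)$.

Represent $g$ by a family over $(D,\partial D)$. On a collar of $\partial W_0$, insert a homotopy from $g$ to $\phi$. We obtain a homotopy equivalence
$$\Psi:D\times W_0\to D\times W_0$$
that is the identity on $\partial D\times W_0$ and is $\phi$ on $D\times\partial W_0$. In particular it is a homeomorphism on the boundary. Its topological normal invariant lies in $[S^{16}\wedge\mathbb{CP}^n,G/\mathrm{Top}]$.

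Extend $\Psi$ over $D\times\mathbb{CP}^n$ by the linear maps $\phi$ on the missing balls. The normal invariant $\nu$ of this extension is the image of that of $\Psi$ under the split injection
$$[S^{16}\wedge\mathbb{CP}^n,G/\mathrm{Top}]\to[S^{16}\wedge\mathbb{CP}^n_+,G/\mathrm{Top}].$$
Since balls are convex, the extension is homotopic rel boundary to the family induced by $g$.

Normal invariants of such families are induced by a map of spaces $\operatorname{hAut}(\mathbb{CP}^n)\to\operatorname{Map}(\mathbb{CP}^n,G/\mathrm{Top})$ [Q]. Thus $\nu$ factors through
$$g\wedge1:S^{16}\wedge\mathbb{CP}^n_+\to\mathcal F\wedge\mathbb{CP}^n_+.$$
By Lemma 4.1, $\nu$ has finite order and induces zero on reduced mod 2 cohomology.

Sullivan's description of $G/\mathrm{Top}$ [MM] is
$$G/\mathrm{Top}[\tfrac12]\simeq BO[\tfrac12],\qquad (G/\mathrm{Top})_{(2)}\simeq\prod_{i\ge1}K(\mathbb Z_{(2)},4i)\times K(\mathbb Z/2,4i-2).$$
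The source of $\nu$ has only even cells. So the elements of finite order in $[S^{16}\wedge\mathbb{CP}^n_+,G/\mathrm{Top}]$ are detected by the mod 2 classes in degrees $4i-2$. Hence $\nu=0$.

The manifold $D\times W_0$ is simply connected and has even dimension at least six. Since $L_{\mathrm{odd}}(\mathbb Z)=0$, the topological surgery sequence [KS] shows that $\Psi$ is homotopic rel boundary to a homeomorphism.

Extend this homeomorphism by the identity to $W$. Its boundary value is $\phi$, so it gives a homeomorphism $M\to M^\phi$. This map is the identity over $B\setminus D$, and restriction to that part is injective on $H^2$. So it is marked, and it lifts to a homeomorphism $X\to X^\phi$. ∎

## 5. Theorem A: there is no diffeomorphism

### The invariant

Let $Y$ be $X$ or $X^\phi$. On $Y$ put $t=L(u+v)$ and $\xi=L(z)$, and set
$$V=(E_0\otimes t)\oplus(L(b)\otimes\xi),\qquad \tau=(N+1)t\oplus(m+1)\xi.$$
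A *structure* on $Y$ is a homotopy class of isomorphisms $\theta:TY\cong_sV\oplus\tau$. If structures exist, they form a torsor under $KO^{-1}(Y)$. A structure gives the zero set $Q$ of a generic section of $V$ an isomorphism $TQ\cong_s\tau$.

Let $d=\dim_{\mathbb C}M$ and $Z=\mathbb{CP}^{2d+1}$. It is important that $Z$ does not depend on $m$.

The bundle $t$ comes from a $2d$-dimensional base, so it has a classifying map $Y\to\mathbb{CP}^d$. Any two such maps become homotopic, as classifying maps, in $Z$. To see this, move the two embeddings of $t^{-1}$ into complementary copies of $\mathbb C^{d+1}$ and interpolate linearly. Using one of these maps and a classifying map for $\xi$, we get a well-defined class
$$I(Y,\theta)=[Q]\in\Omega_*(Z\times\mathbb{CP}^\infty;\tau).$$

Let $\mathcal I(Y)$ be the set of these classes over all structures $\theta$. The line bundles in $V$ and $\tau$ are determined by $h_i,u,v,z$. Therefore
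$$\text{a marked diffeomorphism }X^\phi\to X\text{ forces }\mathcal I(X^\phi)=\mathcal I(X).\tag{1}$$

There is an analogous invariant one stage down. Let $M^*$ be $M$ or $M^\phi$, and let
$$\theta:TM^*\cong_s(E\oplus\mathbb C)\otimes t=(E_0\otimes t)\oplus(N+1)t.$$
The zero set of a generic section of $E_0\otimes t$ defines
$$I_0(M^*,\theta)\in\Omega_*(Z;(N+1)t).$$
The projective bundle formula extends $\theta$ to a structure $\hat\theta$ on $Y$. The tautological section of $L(b)\otimes\xi$ vanishes transversely along $M^*\times\mathbb{CP}^m$. Hence
$$I(Y,\hat\theta)=I_0(M^*,\theta)\times[\mathbb{CP}^m].\tag{2}$$

**Lemma 5.1.** $\mathcal I(X)=\{0\}$.

*Proof.* The manifold $M$ bounds the disc bundle $\Delta=D(t\oplus\mathbb R)$ over $P(E)$, and $T\Delta\cong_s(E\oplus\mathbb C)\otimes t$. Both $E$ and $L(b)\oplus\mathbb C^m$ have even rank. By Lemma 2.1, the maps
$$KO^{-1}(\Delta)=KO^{-1}(P(E))\to KO^{-1}(M)\to KO^{-1}(X)$$
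are isomorphisms.

So *every* structure on $X$ has the form $\hat\theta$ for some $\theta$ that extends over $\Delta$. The zero set of a generic section of $E_0\otimes t$ over $\Delta$ is then a null-bordism for $I_0(M,\theta)$. Now apply (2). ∎

**Lemma 5.2.** *For some $\theta$ we have $I_0(M^\phi,\theta)=J(\phi)\times[\mathbb{CP}^N]$.*

*Proof.* Let $\widehat P=P(E\oplus\mathbb C)$, and write $t$ for its hyperplane bundle. A stable framing of $B$ gives an isomorphism
$$\theta_0:T\widehat P\cong_s(E\oplus\mathbb C)\otimes t,$$
so $I_0$ is defined for $\widehat P$ as well. The section $B=P(\mathbb C)$ has normal bundle $E$, and $t$ is trivial near it. The complement of an open tubular neighbourhood of this section is $W$.

Take two copies of $\widehat P\times[0,1]$. Join them by $D(E)\times[0,1]$, attached to the tubular neighbourhoods in $\widehat P\times\{1\}$ by the identity at one end and by $\phi$ at the other. The result is a bordism $C$ from two copies of $\widehat P$ to $M^\phi$. It is homotopy equivalent to $\widehat P\cup_B\widehat P$. Both $t$ and the projection to $B$ extend over $C$.

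Along $B$, the two pieces of $TC$ are glued by the automorphism $\mathrm{id}\oplus\phi\oplus(-1)$ of $TB\oplus E\oplus\mathbb R$. The two pieces of $(E\oplus\mathbb C)\otimes t$ are glued by the identity.

Put $\theta_0$ on the first piece. On the second, put $\theta_0$ changed by a reflection and by the pullback of the class $[\phi]\in KO^{-1}(B)$, which is its own inverse. These choices agree up to homotopy along $B$. So they give an isomorphism $TC\cong_s(E\oplus\mathbb C)\otimes t$. Its restriction $\theta$ to $M^\phi$ satisfies
$$I_0(M^\phi,\theta)=\pm\big(I_0(\widehat P,\theta_0\cdot[\phi])-I_0(\widehat P,\theta_0)\big).$$

The tautological section of $E_0\otimes t$ on $\widehat P$ vanishes transversely along $B\times\mathbb{CP}^N$. The two structures on this product differ only in the framing of $B$, which is changed by $\phi$ inside $D$. This change adds $J(\phi)$ to the framed bordism class of $B$. The sign is irrelevant because $2J(\phi)=0$. ∎

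### Proof of Theorem A

By Adams' theorem, $J(\phi)\in\pi_{16}^s$ has order two. Apply Lemma 2.2 to a point. It lets us choose $N$, with $n$ even and $n>16$, so that $J(\phi)\times[\mathbb{CP}^N]$ is nonzero over $\mathbb{CP}^\infty$. Then
$$a=J(\phi)\times[\mathbb{CP}^N]\in\Omega_*(Z;(N+1)t)$$
has order two. This choice fixes $M$ and the finite complex $Z$. Fix $b$ as well.

Apply Lemma 2.2 again, now to $a$. Choose $m$ odd and so large that $a\times[\mathbb{CP}^m]\neq0$ and Lemma 3.1 applies.

By (2) and Lemma 5.2, $\mathcal I(X^\phi)$ contains a nonzero element. By (1) and Lemma 5.1, there is no marked diffeomorphism $X^\phi\to X$. By Lemma 3.1 and the remark after it, there is no diffeomorphism $X'\to X$ at all. The two manifolds are homeomorphic by Proposition 4.2. ∎

## 6. Proof of Theorem B

Now take $\ell=4$ and $M=M_2$. The stable tangent bundle of $M$ is the sum of line bundles
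$$T=(E\otimes L(x))\oplus L(2x).$$
Let $\sigma T$ be obtained by applying $\sigma$ to the first Chern class of each summand. Put $\delta=r(T-\sigma T)$.

**Lemma 6.1.** *The element $J(\delta)\in J(M)$ has even order.*

*Proof.* A trivial summand of $E$ gives a section of $P(E)\to B$ on which $x=0$. The part of $M$ over this section is the spin manifold $B\times\mathbb{CP}^1=(S^2)^5$, and $x'=y$ there. With $H=L(y)$, the class $T-\sigma T$ restricts to
$$(n+\beta)(1-H)+(1-H^2)=-(n+2+\beta)(H-1).$$
Since $n$ is even and $2\,r(H-1)=0$, the restriction of $\delta$ is $-r(\beta(H-1))$. This is the pullback of the generator of $\widetilde{KO}(S^{10})$.

By Adams' theorem, that generator has order two in $\pi_{10}BG$. The top cell of $(S^2)^5$ splits off stably, and $BG$ is an infinite loop space. So the pullback also has order two. ∎

Let $e=|J(M)|$, and let $L_1,\dots,L_s$ be the line bundle summands of $(e-1)T$. Let $X$ be the fibre product over $M$ of the bundles $P(\mathbb C\oplus L_i)$. Define $X'$ in the same way from the $\sigma L_i$. These are generalized Bott manifolds, and $\sigma$ extends to an isomorphism of their cohomology rings. We have
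$$TX\cong_s eT,\qquad TX'\cong_s T\oplus(e-1)\sigma T.$$

Thus $J(TX)=0$. By Atiyah duality, there is a stable map $S^{\dim X}\to X$ of degree one.

On the other hand, $J(TX')$ is the pullback of $J(\delta)$. It has even order, because $X'\to M$ has a section.

Suppose $X$ and $X'$ were 2-locally stably equivalent. Then there would be a stable map $S^{\dim X'}\to X'$ of some odd degree $j$. Its dual is a map from the Thom spectrum of $-TX'$ to a sphere, of degree $j$ on the bottom cell.

Adams' mod $j$ Dold theorem [Ad, I, Theorem 1.1] says that a sphere bundle admitting a fibrewise map of degree $j$ to a trivial bundle has $J$-class killed by a power of $j$. So $J(TX')$ would have odd order, a contradiction. ∎

## 7. Proof of Theorem C

We replace the base by $\mathbb{CP}^4$, with generator $h$. Put
$$E=L(2h)\oplus\mathbb C^{10}\oplus5L(-2h)=\bigoplus_{j=1}^{16}L(a_jh).$$
Let $x$ be the hyperplane class of $P(E)$. Let $M=P(\mathbb C\oplus L(2x-h))$ over $P(E)$, with hyperplane class $y$. Set
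$$v=-y,\qquad u=2x-h-v,\qquad x'=x-v.$$
Then
$$H^*(M)=\mathbb Z[h,x,v]/(h^5,\ uv,\ f),\qquad f=\prod_j(x+a_jh).$$

Let $\sigma$ fix $h$, send $x$ to $x'$, and negate $v$. It fixes $u$. We have
$$2^{16}f=\prod_j\big(u+v+(2a_j+1)h\big).$$
The numbers $2a_j+1$ have sum $5+10-15=0$ and sum of cubes $125+10-135=0$. So their first and third elementary symmetric functions vanish. Modulo $h^5$, the polynomial $f$ is therefore even in $u+v$. It follows that
$$\sigma f\equiv f\pmod{(h^5,uv)},\tag{3}$$
and $\sigma$ is an automorphism of $H^*(M)$.

The relations of polynomial degree at most five are generated by $uv$ and $h^5$. Thus $uv$ spans the quadratic relations. Setting $u=0$ and then $v=0$ shows that only multiples of $h$ have zero fifth power. Consequently,
$$\text{every automorphism preserves }\{\pm h\}\text{ and }\{\pm u,\pm v\}.\tag{4}$$

The stable tangent bundle of $M$ is
$$T=5L(h)\oplus(E\otimes L(x))\oplus L(u)\oplus L(v).$$
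Since $rL(v)=rL(-v)$, we get
$$\delta:=r(T-\sigma T)=r\big(E\otimes(L(x)-L(x'))\big).$$
Let $Y=P(\mathbb C\oplus L(-h))\subset M$ be the part over the section of $P(E)$ given by a trivial summand.

**Lemma 7.1.** $J(\delta|_Y)\ne0$.

*Proof.* On $Y$ we have $x=0$, $x'=y$ and $yh=y^2$. Put $H=L(y)$. The Chern character is injective on $K(Y)$, and it gives
$$E(1-H)=(H^2+10+5H^{-2})(1-H)=H^{-2}(1-H)^5+4(H^{-2}-H^2).$$
The last term has zero realification, and $y^5$ generates $H^{10}(Y)$. So $\delta|_Y$ is the pullback of the generator of $\widetilde{KO}(S^{10})$ under the collapse onto the top cell.

Collapsing a section of $Y\to\mathbb{CP}^4$ gives $\mathbb{CP}^5$. The section is a retract, so $[\mathbb{CP}^5,BG]\to[Y,BG]$ is injective. It remains to show $J(\gamma)\ne0$, where $\gamma\in\widetilde{KO}(\mathbb{CP}^5)$ is the pullback of that generator.

The top class is the only unpaired reduced class of $\mathbb{CP}^5$. Accordingly, the torsion subgroup of $\widetilde{KO}(\mathbb{CP}^5)$ is $\mathbb Z/2$, generated by $\gamma$ (see [BB]).

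We use two properties of the cannibalistic class $\rho^3$ [Ad, II, §5]. It sends the generator of $\widetilde{KO}(S^{10})$ to one plus that generator. On a $J$-trivial class it has the form $\psi^3(1+w)/(1+w)$, with $w$ reduced. So $J(\gamma)=0$ would give
$$1+\gamma=\psi^3(1+w)/(1+w)\quad\text{in }KO(\mathbb{CP}^5)[\tfrac13].$$
Rationally, $\psi^3-1$ is injective on reduced $KO$-theory, so $w$ is torsion. But $\psi^3$ fixes $0$ and $\gamma$, so the right side is $1$. This is a contradiction. ∎

**Proof of Theorem C(1).** By (4), Lemma 3.1 applies to $(M,\sigma)$. It gives generalized Bott manifolds $X,X'$ with $b_2=4$ and isomorphic cohomology rings.

Take $m$ large. A homotopy equivalence $F:X'\to X$ may be assumed to induce $\hat\sigma$. Then $TX'-F^*TX$ is the pullback of $\delta$. Its $J$-class is nonzero, by Lemma 7.1 and because $X'\to M$ has a section. This contradicts Atiyah's theorem. ∎

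**Proof of Theorem C(2).** Regard $h,x,v$ as a basis of the characters of a 3-torus. Let this torus act on $S^9\times S^{35}\times S^3$ with the following weights:

- on $S^9$, the weight $h$ five times;
- on $S^{35}$, the sixteen weights $x+a_jh$, together with $x$ and $x'+h$;
- on $S^3$, the weights $u$ and $v$.

Call the quotient $A$. Define $A'$ by replacing the sixteen weights $x+a_jh$ by $x'+a_jh$.

In both cases, any choice of one weight from each sphere is a lattice basis. So $A$ and $A'$ are quasitoric manifolds over $\Delta^4\times\Delta^{17}\times\Delta^1$, with $b_2=3$. Their stable tangent bundles are the sums of the line bundles given by the weights [DJ]. By (3), both have cohomology ring
$$\mathbb Z[h,x,v]\big/\big(h^5,\ uv,\ f\cdot x(x'+h)\big).$$

Statement (4) holds for this ring, with the same proof. Over $\mathbb Q$, the last relation reduces modulo $v$ and modulo $u$, respectively, to nonzero multiples of
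$$u^{18}+4hu^{17}+\cdots\qquad\text{and}\qquad v^{18}-2hv^{17}+\cdots.$$
So an automorphism cannot exchange the lines of $u$ and $v$, and it must act by the same sign on $h$, $u$ and $v$. The only automorphisms are $\pm1$.

A homotopy equivalence $F:A\to A'$ would therefore satisfy
$$TA-F^*TA'=r\big(E\otimes(L(x)-L(x'))\big).$$
In $S^{35}$, set all coordinates to zero except one of weight $x$. This gives a copy of $Y$ in $A$, on which the displayed class is $\delta|_Y$. Lemma 7.1 again contradicts Atiyah's theorem. ∎
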